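# The asymptotic growth of the inf spectrum of moduli space

Claude

*Autonomous unpublished manuscript*

**Abstract.** The inf length of a closed curve is the infimum of its length over all hyperbolic metrics. Let $N_g(L)$ be the number of mapping class group orbits of curves of inf length at most $L$ on a closed surface of genus $g$. Basmajian, Mondal and Parlier proved that $Ae^L/2L\le N_g(L)\le Be^{CL}$. We prove that $N_g(L)\sim c_gL^{3g-4}e^L$, where $c_g$ is an explicit multiple of the Weil–Petersson volume of moduli space. We also prove that the length-minimizing metrics equidistribute with respect to Weil–Petersson measure. Both results extend to punctured surfaces.

## 1. Introduction

Let $S$ be an oriented surface of genus $g$ with $n$ punctures and Euler characteristic $\chi<0$. Its Teichmüller space $\mathcal T$ has real dimension $2d$, where $d=3g-3+n$. Let $\mathrm{Mod}(S)$ be the orientation-preserving mapping class group, which may permute the punctures.

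A *curve* is a free homotopy class of primitive, unoriented, nontrivial, nonperipheral closed curves. It is *filling* if it has positive intersection number with every simple curve. The *inf length* of $\gamma$ is
$$m_\gamma=\inf_{X\in\mathcal T}\ell_\gamma(X).$$
If $\gamma$ fills, the infimum is attained at a unique point $X_\gamma$, its *designer metric*. The *inf spectrum* is the multiset of the numbers $m_\gamma$, one for each mapping class group orbit. For closed $S$, let $N_g(L)$ be the number of orbits with $m_\gamma\le L$.

### Previous results

Basmajian and Mondal [BM] introduced the inf spectrum for filling curves. Using work of Aougab and Souto [AS], they gave an exponential lower bound and a doubly exponential upper bound for its growth. The best bounds we know of are those of Basmajian, Mondal and Parlier [BMP, Theorem 1.1]: for large $L$,
$$\frac16\Big(g+\Big\lfloor\frac{g^2+3}{12}\Big\rfloor\Big)\frac{e^L}{2L}\le N_g(L)\le Be^{CL}.$$
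Here $B$ and $C$ depend on $g$, and their proof gives an exponent $C>6g-4$.

On one fixed closed hyperbolic surface $X$, Basmajian and Parlier [BP] showed that the number of orbits containing a geodesic of length at most $L$ is asymptotic to $e^L/(2L\,|\mathrm{Isom}^+(X)|)$.

### New results

Let $V_{g,n}$ be the orbifold Weil–Petersson volume of $\mathcal M_{g,n}$, with labelled punctures and volume form $\prod d\ell_i\,d\tau_i$ in Fenchel–Nielsen coordinates. Put $V_g=V_{g,0}$.

**Theorem A.** *For every $g\ge2$, as $L\to\infty$,*
$$N_g(L)\sim V_g\left(\frac{L}{12\pi^2(g-1)}\right)^{3g-3}\frac{e^L}{2L}.$$

So the exponential growth rate is exactly $1$, and the count exceeds the earlier lower bound by a factor of order $L^{3g-3}$. For example, the known value $V_2=43\pi^6/2160$ gives
$$N_2(L)\sim\frac{43}{7464960}\,L^2e^L.$$

Theorem A is a special case of a more general statement. Let $G\le\mathrm{Mod}(S)$ have finite index and put $\mathcal M=\mathcal T/G$. A *type* $[\gamma]$ is a $G$-orbit of curves. Integrals over $\mathcal M$ are orbifold integrals: $\int_{\mathcal M}=|Z|^{-1}\int_D$, where $D$ is a fundamental domain and $Z$ is the finite kernel of the action of $G$ on $\mathcal T$. Write $\mathrm{vol}$ for Weil–Petersson measure.

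**Theorem B.** *Suppose $d\ge1$. For every bounded continuous function $f$ on $\mathcal M$,*
$$\lim_{L\to\infty}\frac1{L^{d-1}e^L}\sum_{\substack{[\gamma]\text{ filling}\\ m_\gamma\le L}}f(X_\gamma)=\frac1{2(6\pi^2|\chi|)^d}\int_{\mathcal M}f\,d\mathrm{vol}.$$
*The number of nonfilling types with $m_\gamma\le L$ is $O(L^{d-2}e^L)$. Consequently*
$$\#\{[\gamma]:m_\gamma\le L\}\sim\mathrm{vol}(\mathcal M)\left(\frac L{6\pi^2|\chi|}\right)^d\frac{e^L}{2L}.$$

In particular, designer metrics, ordered by inf length, equidistribute with respect to the Weil–Petersson probability measure.

**Corollary C.** *Among the orbits counted by $N_g(L)$, the proportion that do not fill is asymptotic to $6\pi^2(g-1)V_{g-1,2}/(V_gL)$.*

### Method

We integrate the prime geodesic theorem over moduli space. Each type then contributes the volume of the sublevel set $\{\ell_\gamma\le L\}\subset\mathcal T$. For a typical type this set is almost a round Weil–Petersson ball, with radius of order $L^{-1/2}$. This accounts for the factor $L^d$.

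The main task is to control the atypical types, including those whose designer metrics are very thin. We do this by running the same integration with the Teichmüller volume, for which small balls can be estimated uniformly on all of $\mathcal T$. The argument does not give an error term.

## 2. Background

Constants $c,C>0$ depend only on $S$ and $G$ unless stated otherwise.

The tangent space at $X\in\mathcal T$ is the space $\mathcal B(X)$ of bounded harmonic Beltrami differentials. We write $\|\mu\|$ for the sup norm. For $\|\mu\|<1$, let $X_\mu$ be the quasiconformal deformation of $X$ with coefficient $\mu$. The Teichmüller distance is $d_T=\frac12\log K$. The Weil–Petersson metric $g_{WP}$ is normalized by
$$|\mu|_{WP}^2=2\int_X|\mu|^2\,dA.$$
Gradients and Hessians on $\mathcal T$ refer to $g_{WP}$.

Besides standard hyperbolic geometry [Bu], we use the following results.

**(F1)** With this normalization, the Kähler form is $\sum d\ell_i\wedge d\tau_i$, so the Riemannian volume is $\mathrm{vol}$ [W1]. The path $t\mapsto X_{t\mu}$ has zero Weil–Petersson acceleration at $t=0$ [Ah, W3].

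**(F2)** If $\gamma$ fills, then $\ell_\gamma$ is proper and strictly convex along Weil–Petersson geodesics. Any two points of $\mathcal T$ are joined by such a geodesic [W3]; see also [Ke]. Thus $X_\gamma$ exists and is unique, and the sets
$$E_\gamma(L)=\{X\in\mathcal T:\ell_\gamma(X)\le L\}$$
are connected. The stabilizer $G_\gamma$ fixes $X_\gamma$, so $|G_\gamma|\le42|\chi|$.

**(F3)** The Bers embedding based at $X$, written in terms of harmonic Beltrami differentials, is a holomorphic map $\beta_X:\mathcal T\to\mathcal B(X)$. It satisfies $\|\beta_X\|\le3$ (Nehari) and $\beta_X(X_\mu)=\mu$ for $\|\mu\|<1$ (Ahlfors–Weill). The metric $d_T$ is proper and equals the Kobayashi metric. See [AW] and [Mc, §2].

**(F4)** Let $\nu$ be the $2d$-dimensional Hausdorff measure of $d_T$. Then $\nu(\mathcal M)<\infty$, because the Teichmüller metric is comparable to a Kähler metric of finite volume [Mc, Theorem 1.1].

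**(F5)** For every $X\in\mathcal T$, the spectrum of the Laplacian in $[0,\frac14)$ consists of at most $|\chi|$ eigenvalues, counted with multiplicity [OR].

**(F6)** Fix $X$, and let $\mathcal P_X(L)$ be the set of curves with $\ell_\gamma(X)\le L$. Then $\#\mathcal P_X(L)\sim e^L/2L$. Let $\lambda_\gamma$ be the arclength probability measure on the unit vectors tangent to the geodesic $\gamma$. The average of $\lambda_\gamma$ over $\mathcal P_X(L)$ converges, against bounded continuous functions, to the Liouville probability measure $\lambda$ on $T^1X$, and $\lambda$ is ergodic. The counting and equidistribution are due to Huber, Bowen and Margulis for closed surfaces. See [Ro, Chapter 5] for finite area.

### Unfolding

Let $\Phi(\gamma,X)\ge0$ be a measurable function of a filling curve and a point of $\mathcal T$, invariant under the diagonal action of $G$. For either of the measures $\mathrm{vol}$ and $\nu$,
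$$\int_{\mathcal M}\sum_\gamma\Phi(\gamma,X)=\sum_{[\gamma]}\frac1{|G_\gamma|}\int_{\mathcal T}\Phi(\gamma,X).\tag{1}$$
Indeed, the sum over the orbit of $\gamma$ is $|G_\gamma|^{-1}\sum_{h\in G}\Phi(\gamma,h^{-1}X)$, and the translates of $D$ cover almost every point of $\mathcal T$ exactly $|Z|$ times.

## 3. Three uniform estimates

The first estimate controls derivatives of length by holomorphic extension, an idea used in [Mc].

**Lemma 1.** *For every curve $\gamma$ and every $X\in\mathcal T$,*
$$\ell_\gamma(X_\mu)=\ell_\gamma(X)\Big(1+\sum_{k\ge1}p_k(\mu)\Big)\qquad(\|\mu\|<1),$$
*where $p_k$ is a real homogeneous polynomial of degree $k$ with $|p_k(\mu)|\le2\|\mu\|^k$.*

*Proof.* Let $p_k$ be the Taylor terms at $0$ of $\ell_\gamma(X_\mu)/\ell_\gamma(X)$. Take $\|\mu\|=1$, lift $\mu$ to the upper half-plane, and extend it to the plane by reflection. For complex $t$ with $|t|<1$, the Beltrami equation with coefficient $t\mu$ gives a holomorphic family of quasi-Fuchsian groups.

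The element representing $\gamma$ stays loxodromic. Its multiplier at the repelling fixed point is therefore $e^{\mathcal L(t)}$, with $\mathcal L$ holomorphic, $\operatorname{Re}\mathcal L>0$, and $\mathcal L(t)=\ell_\gamma(X_{t\mu})$ for real $t$. By Carathéodory's inequality, the Taylor coefficients of $\mathcal L$ have modulus at most $2\mathcal L(0)$. ∎

Put $\theta=1/(3\pi|\chi|)$, and define the *defect* of $\gamma$ at $X$ by
$$\delta(\gamma,X)=\frac{|\nabla\ell_\gamma|}{\ell_\gamma}+\Big|\frac{\operatorname{Hess}\ell_\gamma}{\ell_\gamma}-\theta\,g_{WP}\Big|,$$
using the Weil–Petersson vector and operator norms at $X$.

By polarization, the symmetric multilinear form associated with $p_k$ has norm at most $2e^k$. So for $\|\mu\|\le\frac16$, the series in Lemma 1 has derivatives of order at most three bounded independently of $\gamma$. On the same ball, $\ell_\gamma(X_\mu)/\ell_\gamma(X)\in[\frac35,\frac75]$. Hence
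$$\log\ell_\gamma\text{ and }\delta(\gamma,\cdot)\text{ are locally Lipschitz on }\mathcal T,\text{ uniformly in }\gamma.\tag{2}$$

**Lemma 2.** *Let $d\ge1$ and $L\ge1$. If $\gamma$ fills and $m_\gamma\le L$, then*
$$\nu\{X:\ell_\gamma(X)\le L+1,\ d_T(X,X_\gamma)\le L^{-1/2}\}\ge cL^{-d}.$$

*Proof.* Put $r=1/(2\sqrt L)$ and $U=\{(X_\gamma)_\mu:\|\mu\|\le r\}$. At the minimum $X_\gamma$ we have $p_1=0$. So on $U$, Lemma 1 gives
$$\ell_\gamma\le m_\gamma(1+4r^2)\le L+1.$$
Points of $U$ are within Teichmüller distance $\operatorname{artanh}r\le2r$ of $X_\gamma$. It remains to bound $\nu(U)$ from below.

Let $\beta=\beta_{X_\gamma}$. Composing $\beta/3$ with a complex linear functional of norm one gives a holomorphic map from $\mathcal T$ to the unit disc. By (F3), $\beta$ is therefore $3$-Lipschitz from $d_T$ to the sup norm. It maps $U$ onto a ball of radius $r$ in a normed space of real dimension $2d$. The Hausdorff measure of such a ball is $r^{2d}$ times a constant depending only on $d$. Hence $\nu(U)\ge cr^{2d}$. ∎

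For closed surfaces, Wu and Xue [WX] proved the next bound under a mild condition on the systole. We need it with no such condition, and with cusps.

**Lemma 3.** *For all $X\in\mathcal T$ and $L\ge1$, we have $\#\mathcal P_X(L)\le Ce^L/L$.*

*Proof.* Write $X=\Gamma\backslash\mathbb H$. For $x\in X$ with lift $\tilde x$, put
$$Q(x,R)=\#\{h\in\Gamma:\operatorname{dist}(\tilde x,h\tilde x)\le R\}.$$

Let $T_R$ be the operator on $L^2(X)$ that integrates the lift of a function over balls of radius $R\ge1$. It is a function of the Laplacian, whose multiplier is the integral of the spherical function over a ball of radius $R$ [Iw]. Spherical functions are bounded by $1$ on the whole spectrum, and by $C(1+r)e^{-r/2}$ at radius $r$ on $[\frac14,\infty)$. So the multiplier is $O(e^R)$ on $[0,\frac14)$ and $O(Re^{R/2})$ on $[\frac14,\infty)$.

Let $k_x$ be the $\Gamma$-periodization of the indicator function of $B(\tilde x,1)$, and let $b$ be the area of that ball. Unfolding gives
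$$\langle T_{R+2}k_x,k_x\rangle\ge b^2Q(x,R),\qquad \|k_x\|_2^2\le b\,Q(x,2).$$
Let $\varphi_j$ be orthonormal eigenfunctions for the eigenvalues below $\frac14$. Then $|\langle k_x,\varphi_j\rangle|=|T_1\varphi_j(x)|\le b|\varphi_j(x)|$. The spectral theorem yields
$$Q(x,R)\le Ce^R\sum_j|\varphi_j(x)|^2+CRe^{R/2}Q(x,2).\tag{3}$$

Let $\iota(x)$ be the injectivity radius. The description of the thin part by collars and cusps gives
$$Q(x,2)\le C(1+1/\iota(x)),\qquad \operatorname{area}\{\iota<r\}\le Cr.$$
So the integral of $Q(x,2)$ over $X'=\{\iota\ge e^{-L-2}\}$ is at most $CL$. By (3) and (F5),
$$\int_{X'}Q(x,L+2)\,dA\le Ce^L+CL^2e^{L/2}\le Ce^L.\tag{4}$$

Now let $1<\ell_\gamma(X)\le L$. The geodesic $\gamma$ meets $\{\iota\ge\frac12\}$, because the only primitive closed geodesics in the complement are the short cores of collars. The function $\log\sinh\iota$ is $1$-Lipschitz, so the $1$-neighbourhood of $\gamma$ lies in $X'$.

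In the annulus $\langle\gamma\rangle\backslash\mathbb H$, the $1$-neighbourhood of the core has area $2\sinh(1)\,\ell_\gamma(X)$. Lifts of its points are displaced by $\gamma$ at most $L+2$. Unfolding the integral in (4) by conjugacy classes of $\Gamma$ therefore gives
$$\sum_{1<\ell_\gamma(X)\le L}\ell_\gamma(X)\le Ce^L.$$
So for each integer $k\ge1$, at most $Ce^k/k$ curves have length in $(k,k+1]$. At most $d$ curves have length at most $1$. Summing over $k$ proves the lemma. ∎

## 4. Typical geodesics on a fixed surface

Fix $X\in\mathcal T$. In this section constants may depend on $X$.

Thurston proposed measuring tangent vectors by the Hessian of the length of a random geodesic. For closed surfaces, Wolpert [W2] proved that this gives a multiple of the Weil–Petersson metric; see also Wolf [Wf]. We prove the form we need directly, so as to include cusps and fix the constant.

**Lemma 4.** *For each $\mu\in\mathcal B(X)$ there are bounded continuous functions $F_1,F_2$ on $T^1X$ such that, for every curve $\gamma$,*
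$$\frac{d\ell_\gamma(\mu)}{\ell_\gamma}=\int F_1\,d\lambda_\gamma,\qquad\frac{\operatorname{Hess}\ell_\gamma(\mu,\mu)}{\ell_\gamma}=\int F_2\,d\lambda_\gamma.$$
*Moreover $\int F_1\,d\lambda=0$ and $\int F_2\,d\lambda=\theta|\mu|^2_{WP}$.*

*Proof.* Use the strip $\Sigma=\{z=x+iy:|y|<\pi/2\}$, with hyperbolic metric $|dz|/\cos y$. Integrals, gradients and Laplacians on $\Sigma$ and its quotients are Euclidean.

For $v\in T^1X$, let $\pi_v:\Sigma\to X$ be the holomorphic covering that sends the vector $\partial_x$ at $0$ to $v$. The geodesic flow corresponds to translation in $x$. The pullback of $\mu$ has coefficient $\mu_v=\cos^2y\,\overline{\phi_v}$, with $\phi_v$ holomorphic. Put
$$\psi_v=\sin 2y\,\operatorname{Re}\phi_v,\qquad\text{so that}\quad|\psi_v|\le2\|\mu\|/\cos y.$$

*Step 1: variation formulas.* Let $v$ be tangent to $\gamma$. Write $\ell(t)=\ell_\gamma(X_{t\mu})$, $\ell=\ell(0)$, and $\Omega=\Sigma/\ell\mathbb Z$.

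The annular cover of $X_{t\mu}$ associated with $\gamma$ is $\Omega$ with conformal structure $|dz+t\mu_v\,d\bar z|$. Its modulus is $\pi/\ell(t)$. Writing $\mu_v=a+ib$, Dirichlet's principle gives
$$\pi\ell(t)=\min_{u\in H_0^1(\Omega)}\int_\Omega\langle B_t\nabla(y+u),\nabla(y+u)\rangle,$$
where
$$B_t=\frac{(1+t^2|\mu_v|^2)I-2tM}{1-t^2|\mu_v|^2},\qquad M=\begin{pmatrix}a&b\\ b&-a\end{pmatrix}.$$
The minimizer satisfies $\|\nabla u\|_2=O(t)$. For $u$ of this size, the energy is
$$\pi\ell+2t\int_\Omega a+2t^2\int_\Omega|\mu_v|^2-4t\int_\Omega(bu_x-au_y)+\int_\Omega|\nabla u|^2+O(t^3).$$
The Cauchy–Riemann equations give $b_x-a_y=\psi_v$. Integrating by parts and minimizing, we get
$$\pi\ell'(0)=2\int_\Omega a,\qquad\pi\ell''(0)=4\int_\Omega|\mu_v|^2-8\int_\Omega\psi_v(-\Delta)^{-1}\psi_v,$$
where $\Delta$ has Dirichlet boundary conditions.

Let $H$ be the Green function of $-\Delta$ on $\Sigma$. Its periodization is the Green function of $\Omega$. By (F1), the two required formulas hold with
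$$F_1(v)=\frac2\pi\int\operatorname{Re}\mu_v(iy)\,dy,$$
$$F_2(v)=\frac4\pi\int|\mu_v(iy)|^2dy-\frac8\pi\int\!\!\int_\Sigma H(iy,z')\,\psi_v(iy)\,\psi_v(z')\,dx'dy'\,dy.$$

The function $H_\xi(y,y')=\int_{\mathbb R}H(iy,x'+iy')\cos(\xi x')\,dx'$ is the Dirichlet Green function of $\xi^2-\partial_y^2$ on $(-\frac\pi2,\frac\pi2)$. It satisfies $0\le H_\xi\le H_0\le\frac\pi2\min(\cos y,\cos y')$. In particular,
$$\iint\frac{H_0(y,y')}{\cos y\,\cos y'}\,dy\,dy'<\infty.\tag{5}$$
So $F_1$ and $F_2$ are bounded, and they are continuous by dominated convergence.

*Step 2: correlations.* Rotating $\Sigma$ hyperbolically about $0$ rotates $v$, and this preserves $\lambda$. So the holomorphic tensors
$$\Big(\int\phi_v(z)\,d\lambda\Big)dz^2,\qquad\Big(\int\phi_v(z)\phi_v(z')\,d\lambda\Big)dz^2\,dz'^2$$
are invariant under these rotations. In a disc coordinate, rotation multiplies every Taylor monomial of either tensor by a nontrivial character. Both tensors therefore vanish. In particular $\int F_1\,d\lambda=0$.

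Let $\sigma$ be the mean of $|\mu|^2$ on $X$, so that $\sigma=|\mu|_{WP}^2/(4\pi|\chi|)$. For fixed $z$, the map $v\mapsto\pi_v(z)$ pushes $\lambda$ to normalized area, by invariance of Haar measure. Thus $\int|\mu_v(z)|^2d\lambda=\sigma$. A function holomorphic in $z$ and antiholomorphic in $z'$ is determined by its values on the diagonal, so
$$\int\phi_v(z)\overline{\phi_v(z')}\,d\lambda=\frac{\sigma}{\cosh^4\frac{z-\bar z'}2}=\sigma\int_{\mathbb R}q(\xi)e^{i\xi(z-\bar z')}d\xi,\qquad q(\xi)=\frac{4\xi(1+\xi^2)}{3\sinh\pi\xi}.$$
The last equality is the classical Fourier transform of $\cosh^{-4}$. Setting $h_\xi(y)=e^{-\xi y}\sin2y$, we obtain
$$\int\psi_v(iy)\psi_v(z')\,d\lambda=\frac\sigma2\int_{\mathbb R}q(\xi)h_\xi(y)h_\xi(y')\cos(\xi x')\,d\xi.$$
Hence
$$\int F_2\,d\lambda=4\sigma-\frac{4\sigma}\pi\int_{\mathbb R}q(\xi)J(\xi)\,d\xi,\qquad J(\xi)=\iint H_\xi(y,y')h_\xi(y)h_\xi(y')\,dy\,dy'.$$
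Fubini's theorem applies by (5), since
$$\int q(\xi)e^{-\xi(y+y')}d\xi=\cos^{-4}\tfrac{y+y'}2\le(\cos y\cos y')^{-2}.$$

*Step 3: the constant.* The solution of $(\xi^2-\partial_y^2)u=h_\xi$ that vanishes at $\pm\pi/2$ is
$$u(y)=e^{-\xi y}\,\frac{\sin2y-\xi(1+\cos2y)}{4(1+\xi^2)}.$$
Using $\int_{-\pi/2}^{\pi/2}e^{-2\xi y+2iky}dy=(-1)^k\sinh(\pi\xi)/(\xi-ik)$ for $k=0,1,2$, we find
$$J(\xi)=\frac{(2+5\xi^2)\sinh\pi\xi}{4\xi(1+\xi^2)^2(4+\xi^2)},\qquad q(\xi)J(\xi)=\frac2{4+\xi^2}-\frac1{3(1+\xi^2)}.$$
So $\int qJ=2\pi/3$, and $\int F_2\,d\lambda=\frac43\sigma=\theta|\mu|_{WP}^2$. ∎

**Lemma 5.** *For each $\varepsilon>0$, the number of $\gamma\in\mathcal P_X(L)$ with $\delta(\gamma,X)>\varepsilon$ is $o(e^L/L)$.*

*Proof.* Let $F$ be bounded and continuous on $T^1X$, with $\int F\,d\lambda=0$. Let $F^T$ be its average along the geodesic flow for time $T$. Since $\int F\,d\lambda_\gamma=\int F^T\,d\lambda_\gamma$, (F6) gives
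$$\limsup_{L\to\infty}\frac1{\#\mathcal P_X(L)}\sum_{\gamma\in\mathcal P_X(L)}\Big|\int F\,d\lambda_\gamma\Big|\le\int|F^T|\,d\lambda.$$
The right side tends to $0$ as $T\to\infty$, by ergodicity.

Apply this to $F_1$ and $F_2-\theta|\mu|_{WP}^2$, with $\mu$ running through a real basis of $\mathcal B(X)$ and the pairwise sums of its elements. It follows that the mean of $\delta(\gamma,X)$ over $\mathcal P_X(L)$ tends to $0$. ∎

The next lemma is proved in [BP] for closed surfaces. The same idea works with cusps.

**Lemma 6.** *The number of $\gamma\in\mathcal P_X(L)$ preserved by a nontrivial orientation-preserving isometry of $X$ is $O(e^{L/2})$.*

*Proof.* Write $X=\Gamma\backslash\mathbb H$, and let $\Lambda$ be the normalizer of $\Gamma$ in $\mathrm{PSL}_2(\mathbb R)$. It is a lattice containing $\Gamma$ with finite index. For $\gamma$ as in the statement, the stabilizer in $\Lambda$ of an axis of $\gamma$ strictly contains $\langle\gamma\rangle$. So it contains either a translation of length at most $L/2$, or two half-turns with distinct centres at most $L/2$ apart.

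In the first case, move the axis by $\Gamma$ so that it meets a fixed compact set. The translation then moves a fixed base point by at most $L/2+O(1)$, and it determines the axis.

In the second case, move one centre by $\Gamma$ into a fixed finite set. The other centre lies in one of finitely many $\Lambda$-orbits, and the two centres determine the axis.

In both cases the bound follows because a $\Lambda$-orbit has $O(e^R)$ points in a ball of radius $R$. ∎

## 5. Upper bounds and exceptional types

Put $A(L)=L^{d-1}e^L$, and let $\mathcal F(L)$ be the set of filling types with $m_\gamma\le L$.

**Proposition 7.** *Let $d\ge1$.*

1. *$\#\mathcal F(L)\le CA(L)$ for all $L\ge1$.*
2. *For each $\eta>0$ there is a compact set $K\subset\mathcal M$ such that, for all $L\ge1$, at most $\eta A(L)$ types in $\mathcal F(L)$ have $X_\gamma\notin K$.*
3. *For each $\varepsilon>0$, only $o(A(L))$ types in $\mathcal F(L)$ have $\delta(\gamma,X_\gamma)>\varepsilon$.*
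4. *Only $o(A(L))$ types in $\mathcal F(L)$ have $G_\gamma\ne1$.*

*Proof.* For a subset $\mathcal E\subset\mathcal F(L)$, set
$$u_{\mathcal E}(X)=Le^{-L}\,\#\{\gamma\in\mathcal P_X(L+1):[\gamma]\in\mathcal E,\ d_T(X,X_\gamma)\le L^{-1/2}\}.$$
By (1), Lemma 2 and the bound on $|G_\gamma|$,
$$\#\mathcal E\le CA(L)\int_{\mathcal M}u_{\mathcal E}\,d\nu.\tag{6}$$
Lemma 3 gives $u_{\mathcal E}\le C$, and $\nu(\mathcal M)<\infty$ by (F4). This proves part 1.

For part 2, choose a compact set $K_0$ with $\nu(\mathcal M\setminus K_0)$ small, and let $K$ be its closed $1$-neighbourhood for $d_T$. If $\mathcal E$ consists of the types with $X_\gamma\notin K$, then $u_{\mathcal E}$ vanishes on $K_0$. Now apply (6).

For parts 3 and 4, let $\mathcal E$ be the set of types in question. By (6) and dominated convergence, it suffices to show that $u_{\mathcal E}(X)\to0$ for each fixed $X$.

In part 3, once $L$ is large, (2) shows that every curve counted by $u_{\mathcal E}(X)$ has $\delta(\gamma,X)>\varepsilon/2$. Lemma 5 applies.

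In part 4, proper discontinuity shows that, once $L$ is large, the stabilizer of any point within distance $L^{-1/2}$ of $X$ also fixes $X$. So for every curve counted, $G_\gamma$ is a nontrivial group of isometries of $X$ preserving $\gamma$. Lemma 6 applies. ∎

When $d=0$, the space $\mathcal T$ is a point, and the bound in part 1 holds by Lemma 3.

**Proposition 8.** *For $d\ge1$, the number of nonfilling types with $m_\gamma\le L$ is $O(L^{d-2}e^L)$.*

*Proof.* Since $G$ has finite index, we may assume $G=\mathrm{Mod}(S)$. There are finitely many types of simple curves, so let $\gamma$ be nonsimple and nonfilling.

Choose a maximal system $\alpha$ of disjoint simple curves that are disjoint from $\gamma$. It is nonempty, and $\gamma$ fills a component $W$ of $S\setminus\alpha$. Regard $W$ as a punctured surface. Its Teichmüller space has complex dimension $d(W)\le d-1$. Let $m_\gamma^W$ be the inf length of $\gamma$ in $W$. We claim that
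$$m_\gamma^W\le m_\gamma.\tag{7}$$

This is known (compare [BM, BMP]), and here is a short proof. For $X\in\mathcal T$, the cover $X_W$ associated with $\pi_1(W)$ is conformally a compact surface minus finitely many points and disjoint closed discs. Removing only one interior point from each disc gives $Y\in\mathcal T(W)$ and a holomorphic inclusion $X_W\subset Y$. The Schwarz–Pick lemma gives $\ell_\gamma(Y)\le\ell_\gamma(X_W)=\ell_\gamma(X)$, which proves (7).

There are finitely many orbits of pairs $(\alpha,W)$, and every mapping class of $W$ that fixes each puncture extends to $S$. Apply Proposition 7(1) to $W$ and its pure mapping class group. By (7), each orbit of pairs accounts for $O(L^{d(W)-1}e^L)$ types. ∎

## 6. The volume of a typical sublevel set

From now on $d\ge1$. Balls and distances in this section are Weil–Petersson.

**Lemma 9.** *Let $K\subset\mathcal T$ be the preimage of a compact subset of $\mathcal M$, and let $\varepsilon>0$ be sufficiently small in terms of $K$. Suppose that*
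$$X\in K,\qquad\delta(\gamma,X)\le\varepsilon,\qquad\frac L{1+\varepsilon}\le\ell_\gamma(X)\le L.\tag{8}$$
*Then $\gamma$ fills, $E_\gamma(L)$ has diameter $O(\sqrt\varepsilon)$, and*
$$\mathrm{vol}\,E_\gamma(L)=\big(1+O(\sqrt\varepsilon)\big)\Big(\frac{2\pi}{\theta L}\Big)^d\frac{(L-m_\gamma)^d}{d!}.$$
*The implied constants depend only on $K$.*

*Proof.* Put $r=\sqrt{12\varepsilon/\theta}$. For small $\varepsilon$ we have $r\le1$, and all balls used below are relatively compact convex normal balls with uniformly bounded curvature. By (2) and (8),
$$\operatorname{Hess}\ell_\gamma=\big(1+O(\sqrt\varepsilon)\big)\,\theta L\,g_{WP}\quad\text{on }B(X,4r).\tag{9}$$
In particular, the Hessian there is at least $\frac12\theta\,\ell_\gamma(X)\,g_{WP}$. So if $Y$ is at distance $r$ from $X$,
$$\ell_\gamma(Y)\ge\ell_\gamma(X)\big(1-\varepsilon r+\tfrac14\theta r^2\big)\ge(1+2\varepsilon)\,\ell_\gamma(X)>L.$$
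The component of $E_\gamma(L)$ containing $X$ therefore lies in $B(X,r)$.

Suppose $\gamma$ had zero intersection number with a simple curve. Twisting $X$ along that curve would give a path in $E_\gamma(L)$ that leaves every compact subset of $\mathcal T$, which is impossible. So $\gamma$ fills. By (F2), all of $E_\gamma(L)$, including $X_\gamma$, lies in $B(X,r)$.

For $Y\in B(X_\gamma,3r)$, Taylor's formula and (9) give
$$\ell_\gamma(Y)-m_\gamma=\big(1+O(\sqrt\varepsilon)\big)\,\tfrac12\theta L\operatorname{dist}(Y,X_\gamma)^2.$$
Since $E_\gamma(L)\subset B(X_\gamma,2r)$, it lies between two balls centred at $X_\gamma$ whose radii have the form
$$\rho=\big(1+O(\sqrt\varepsilon)\big)\sqrt{2(L-m_\gamma)/(\theta L)}=O(\sqrt\varepsilon).$$
Such a ball has volume $(1+O(\rho^2))\,\pi^d\rho^{2d}/d!$. ∎

## 7. Proofs of the main results

### Theorems A and B

First let $f\ge0$ be continuous with compact support in $\mathcal M$. Let $K\subset\mathcal T$ be the preimage of its support. Put
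$$N_f(L)=\sum_{[\gamma]\in\mathcal F(L)}f(X_\gamma),\qquad R_f(L)=\sum_{[\gamma]\in\mathcal F(L)}f(X_\gamma)\frac{(L-m_\gamma)^d}{d!},$$
$$c_f=\frac12\Big(\frac\theta{2\pi}\Big)^d\int_{\mathcal M}f\,d\mathrm{vol}.$$
Since $2\pi/\theta=6\pi^2|\chi|$, we must show that $N_f(L)/A(L)\to c_f$. We first prove this for $R_f$.

*Step 1: the weights.* By Proposition 7(1), for $L\geq 1$ and each integer $k\ge0$, at most $Ce^{-k}A(L)$ types in $\mathcal F(L)$ have $L-m_\gamma\in[k,k+1)$. So for every $\mathcal E\subset\mathcal F(L)$ and every integer $k_0\ge0$,
$$\sum_{[\gamma]\in\mathcal E}(L-m_\gamma)^d\le k_0^d\,\#\mathcal E+CA(L)\sum_{k\ge k_0}(k+1)^de^{-k}.\tag{10}$$
This sum is therefore always $O(A(L))$. It is $o(A(L))$ whenever $\#\mathcal E=o(A(L))$.

*Step 2: integrating the prime geodesic theorem.* Fix a small $\varepsilon>0$. Call $\gamma$ *good* if (8) holds for some $X$. This property depends on $L$ and is $G$-invariant. By Lemma 9, good types belong to $\mathcal F(L)$.

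For each fixed $X\in K$, (F6) and Lemma 5 show that the number of good curves in $\mathcal P_X(L)$ is asymptotic to $e^L/2L$. Lemma 3 allows dominated convergence, so
$$\int_{\mathcal M}f(X)\,\#\{\gamma\in\mathcal P_X(L)\text{ good}\}\,d\mathrm{vol}=\Big(\int_{\mathcal M}f\,d\mathrm{vol}+o(1)\Big)\frac{e^L}{2L}.$$
By (1), the left side equals
$$\sum_{[\gamma]\text{ good}}\frac1{|G_\gamma|}\int_{E_\gamma(L)}f\,d\mathrm{vol}.$$
Apply Lemma 9 and the uniform continuity of $f$, and multiply by $(\theta L/2\pi)^d$. This gives
$$\sum_{[\gamma]\text{ good}}\frac{f(X_\gamma)+e_\gamma}{|G_\gamma|}\cdot\frac{(L-m_\gamma)^d}{d!}=(c_f+o(1))A(L).\tag{11}$$
Here $|e_\gamma|\le\omega(\varepsilon)$, where $\omega$ is independent of $\gamma$ and $L$, and $\omega(\varepsilon)\to0$ as $\varepsilon\to0$.

*Step 3: removing the exceptions.* The left side of (11) differs from $R_f(L)$ in three ways.

- The errors $e_\gamma$ contribute $O(\omega(\varepsilon)A(L))$, by (10).
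- Types with $G_\gamma\ne1$ contribute $o(A(L))$ to either sum, by Proposition 7(4) and (10).
- Types that are not good are omitted. Suppose such a type lies in $\mathcal F(L)$ and has $f(X_\gamma)\ne0$. Then $X_\gamma\in K$, so either $\delta(\gamma,X_\gamma)>\varepsilon$ or $m_\gamma<L/(1+\varepsilon)$. By parts 3 and 1 of Proposition 7, there are $o(A(L))$ such types. By (10) they contribute $o(A(L))$.

Letting $L\to\infty$ and then $\varepsilon\to0$, we obtain $R_f(L)/A(L)\to c_f$.

*Step 4: removing the weights.* Suppose $u$ is nondecreasing and $U(L)=\int_0^Lu$ satisfies $U/A\to c_f$. For $h>0$,
$$\frac{U(L)-U(L-h)}h\le u(L)\le\frac{U(L+h)-U(L)}h.$$
Since $A(L\pm h)/A(L)\to e^{\pm h}$, all limit points of $u/A$ lie between $c_f(1-e^{-h})/h$ and $c_f(e^h-1)/h$. Letting $h\to0$ gives $u/A\to c_f$.

The function $R_f$ is the $d$-fold iterated integral of $N_f$. The function $N_f$ and all its iterated integrals are nondecreasing. Applying the observation $d$ times gives $N_f/A\to c_f$.

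*Step 5: general test functions.* By linearity, the limit holds for all compactly supported continuous $f$. For bounded continuous $f$, multiply by a compactly supported cutoff with values in $[0,1]$ that equals $1$ on a large compact set. By Proposition 7(2) and the finiteness of $\mathrm{vol}(\mathcal M)$, this changes $N_f(L)/A(L)$ and $c_f$ by arbitrarily small amounts, uniformly in $L\ge1$. So the limit holds for $f$.

Taking $f=1$ and adding Proposition 8 completes the proof of Theorem B. Theorem A is the case $n=0$, $G=\mathrm{Mod}(S)$, where $|\chi|=2g-2$. ∎

### Corollary C

Let $S$ be closed, and use the notation of Proposition 8. Pairs $(\alpha,W)$ with $d(W)\le d-2$ account for $O(L^{d-3}e^L)$ types. We have $d(W)=d-1$ exactly when $\alpha$ is a single nonseparating curve. Then $W$ has genus $g-1$ and two punctures.

If $\gamma$ fills this $W$, then $\alpha$ is the only simple curve disjoint from $\gamma$. All nonseparating curves lie in one orbit, and the stabilizer of $\alpha$ acts on the curves of $W$ through the whole of $\mathrm{Mod}(W)$. So these types in $S$ correspond bijectively to the $\mathrm{Mod}(W)$-orbits of filling curves in $W$.

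Pinching $\alpha$ with the other Fenchel–Nielsen coordinates fixed shows that $m_\gamma\le m_\gamma^W$. Hence equality holds in (7).

The group $\mathrm{Mod}(W)$ may exchange the two punctures, so the corresponding moduli space has volume $\frac12V_{g-1,2}$. Also $\chi(W)=\chi(S)$. Theorem B, applied to $W$, shows that the number of nonfilling orbits is asymptotic to
$$\frac12V_{g-1,2}\left(\frac L{12\pi^2(g-1)}\right)^{3g-4}\frac{e^L}{2L}.$$
Dividing by the formula in Theorem A proves the corollary. ∎
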